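\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{requirement}{Requirement}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\newtheorem*{remark*}{Remark}

\def\1{\mathbf{1}}
\def\F{\mathbf{F}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\W{\mathcal{W}}
\def\port{\mathfrak{p}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\bad}{bad}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\std}{std}

\begin{document}

\title[Strong convergence and large girth]{Strong convergence of random representations conditioned on large girth}
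\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a uniformly random $d$-regular graph on $n$ vertices, conditioned to have girth greater than $R$, is almost Ramanujan for all $R\le\log_{d-1}n-O(\log\log n)$. In the same range, conditioned random permutation representations of free groups converge strongly to the regular representation. As an application, in every large genus $g$ there is a closed hyperbolic surface with systole at least $\log g-O(\log\log g)$ and spectral gap at least $1/4-o(1)$. The proof builds on the fractional-power form of the polynomial method due to Barbieri and Jezernik. Conditioning on girth $c\log_{d-1}n$ changes the expansion parameter of expected traces from $1/n$ to roughly $n^{c-1}$. We obtain this expansion by switchings, and we show that its leading coefficients are tempered using Talagrand's inequality.
\end{abstract}

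\maketitle

\section{Introduction}

\subsection{Expanders of large girth}

There are two classical ways in which a $d$-regular graph on $n$ vertices can imitate the $d$-regular tree. The first is spectral. A sequence of such graphs is \emph{almost Ramanujan} if the adjacency operators satisfy
\[
\|\mathcal A|_{\1^\perp}\|\le 2\sqrt{d-1}+o(1),
\]
which is optimal by the Alon--Boppana bound. The second is to have large \emph{girth}, the length of a shortest cycle. Erd\H{o}s and Sachs \cite{ES} showed that girth $\log_{d-1}n-O(1)$ can be attained in every degree. When $d-1$ is a prime power, arithmetic constructions give Ramanujan graphs of logarithmic girth \cite{LPS,Mar,Mor}.

\subsubsection*{Girth in random graphs}
By Friedman's theorem \cite{Fri,Bor}, a uniformly random $d$-regular graph is almost Ramanujan with high probability. Its girth, however, is bounded in probability \cite{Bol}, so the theorem says nothing about typical graphs of logarithmic girth.

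Consider girth $c\log_{d-1}n$. McKay, Wormald and Wysocka \cite{MWW} counted these graphs for $c<1/2$. Linial and Simkin \cite{LS} constructed many of them for every $c<1$ by a random greedy process. On the spectral side, the closest result we know is due to Paredes \cite{Par}. He obtains almost Ramanujan graphs for $c<1/4$ by modifying a random graph near its short cycles. This leaves a basic question: \emph{is a typical regular graph of logarithmic girth almost Ramanujan?}

\subsubsection*{Hyperbolic surfaces}
For a closed hyperbolic surface $X$ of large genus $g$, the corresponding invariants are the systole $\sys(X)$ and the first nonzero Laplace eigenvalue $\lambda_1(X)$, whose asymptotically optimal value is $1/4$. See \cite{MN,Pet} for recent surveys. Hide and Magee \cite{HM} constructed surfaces with $\lambda_1\to1/4$, and Louder and Magee \cite{LM} found them among the covers of a fixed closed surface. A near-optimal gap is now known to be typical for the new spectrum of random covers \cite{MPvH} and for Weil--Petersson surfaces \cite{AM,HMT}. In both models the systole is bounded in probability \cite{PZ,MP}.

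Logarithmic systoles occur in congruence covers \cite{BS}, and in every large genus by \cite{KS,LP}. For congruence covers, Selberg's conjecture would give a gap of $1/4$, but the known bound is $975/4096$ \cite{Kim}. To our knowledge, even the existence question has been open: \emph{can closed hyperbolic surfaces have logarithmic systole and $\lambda_1\to1/4$ at the same time?}

\subsection{The polynomial method}

Let $\lambda$ be the regular representation of a group $\Gamma$. Random unitary representations $\pi_N$ \emph{converge strongly} to $\lambda$ if $\|\pi_N(x)\|\to\|\lambda(x)\|$ in probability for each $x\in\C[\Gamma]$. The polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV} derives the upper bound from two inputs.
\begin{enumerate}[A.]
\item \emph{Expansion:} expected normalized traces have a well-controlled expansion in $1/N$. Magee, Puder and van Handel \cite{MPvH} showed that an error of $(Cs)^{Cs}N^{-s}$ after $s$ terms is enough.
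\item \emph{Temperedness:} the first correction term does not see any spectrum beyond $\|\lambda(x)\|$.
\end{enumerate}

\subsubsection*{Fractional powers}
Our starting point is the work of Barbieri and Jezernik \cite{BJ} on free products of finite groups. There, torsion forces the expansion to run in powers of $N^{-1/\mu}$. Their key observation is that the method tolerates this slower parameter, provided that the first $\mu$ correction terms are all tempered. Girth restrictions lead to the same situation for a different reason.

\begin{example*}
Let $R=c\log_{d-1}n$ with $0<c<1/2$. By \cite{MWW}, a random $d$-regular graph has girth greater than $R$ with probability $\exp(-n^{c+o(1)})$. The conclusion of Friedman's theorem fails with probability at least $n^{-O(1)}$, because of small components. So one cannot simply divide by the probability of the conditioning event.

The local effect of the conditioning is much milder. Given an edge in a graph of girth greater than $R$, only $O((d-1)^R)$ other edges create a short cycle when exchanged with it. This suggests the expansion parameter $(d-1)^R/n=n^{-1/\mu}$, where $\mu=1/(1-c)$.
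\end{example*}

\subsection{Expansion under girth restrictions}

We answer both questions affirmatively. For graphs, the result holds up to $O(\log\log n)$ below the Erd\H{o}s--Sachs bound.

\begin{theorem}[random graphs of large girth]\label{thm:graphs}
Fix $d\ge3$, and let $R=R(n)\ge2$ be integers with $(d-1)^R\le n/(\log n)^{14}$. For $dn$ even, choose a graph uniformly among the $d$-regular graphs on $\{1,\dots,n\}$ of girth greater than $R$. Then $\|\mathcal A|_{\1^\perp}\|\to2\sqrt{d-1}$ in probability as $n\to\infty$.
\end{theorem}

The theorem of Bordenave and Collins \cite{BC} extends in the same way. Write $\std$ for the restriction of the permutation representation of $\Sym(N)$ to $\1^\perp$.

\begin{theorem}[strong convergence at large girth]\label{thm:free}
Fix $r\ge2$, and let $R=R(N)\ge1$ be integers with $(2r-1)^R\le N/(\log N)^{14}$. Choose $\phi_N$ uniformly among the homomorphisms $\F_r\to\Sym(N)$ under which no nontrivial element of length at most $R$ has a fixed point. Then $\std\circ\phi_N$ converges strongly to $\lambda$.
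\end{theorem}

Our estimates allow forbidden sets of words other than balls. This is what makes them applicable to closed surfaces.

\begin{theorem}[large systole and near-optimal gap]\label{thm:surfaces}
Let $X$ be a closed connected orientable hyperbolic surface. There are a constant $C_X$ and, for all large $N$, connected covers $X_N\to X$ of degree $N$ such that
\[
\sys(X_N)\ge\log N-C_X\log\log N
\]
and every new Laplace eigenvalue of $X_N$ is at least $1/4-o(1)$.
\end{theorem}

\begin{example*}
The Bolza surface is arithmetic, has genus $2$, and has $\lambda_1\approx3.84$ \cite{SU}. Its connected covers of degree $g-1$ have genus $g$. Hence in \emph{every} large genus $g$ there is a closed arithmetic surface with
\[
\sys\ge\log g-O(\log\log g)\qquad\text{and}\qquad\lambda_1\ge\tfrac14-o(1).
\]
Our claim of novelty concerns the two bounds together.
\end{example*}

\subsection{Methods}

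We treat all three theorems in one model. Let $\Gamma=G_1*\cdots*G_m$, where each factor is a nontrivial finite group or an infinite cyclic group with a fixed generator. The \emph{letters} are the nontrivial elements of the finite factors, the fixed generators, and their inverses. A word is \emph{reduced} if no two consecutive letters are mutually inverse or lie in the same finite factor. A nonempty word $w$ is \emph{cyclically reduced} if $ww$ is reduced. Every element of infinite order is conjugate to a cyclically reduced word, and such words are shortest in their conjugacy class.

We write $|\gamma|$ for the length of the reduced word of $\gamma$. For $x=\sum x_\gamma\gamma\in\C[\Gamma]$, put $\|x\|_1=\sum|x_\gamma|$, and let $|x|$ be the maximum of $1$ and the lengths occurring in $x$. The letter $C$ denotes constants depending only on $\Gamma$, which may change from line to line.

By an \emph{action} we mean a right action of $\Gamma$ in which the finite factors act freely. Thus nontrivial torsion elements never have fixed points. Actions on $[N]=\{1,\dots,N\}$ exist when $N$ is a multiple of the least common multiple $m_0$ of the orders of the finite factors, and we call such $N$ \emph{admissible}. An action $\phi$ defines a representation $(\phi(\gamma)\xi)(v)=\xi(v\gamma)$. For an action on $[N]$, we write $\pi_N$ for the restriction to $\1^\perp$ and put $\tr=N^{-1}\Tr$.

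Let $\W$ be a nonempty finite set of cyclically reduced words. We always assume that $\W$ is \emph{hereditary}: every subword of a word in $\W$ either has finite order or is conjugate to a word in $\W$. Put
\[
D=|\W|,\qquad \ell=\max_{w\in\W}|w|.
\]
An action is \emph{$\W$-free} if no word in $\W$ has a fixed point. We denote by $\P_0$ the uniform measure on all actions on $[N]$. The symbols $\P$ and $\E$ refer to the uniform measure on the $\W$-free ones.

\subsubsection*{The polynomial method at scale $\Delta$}
In the applications $\W$ grows with $N$. We nevertheless freeze $\W$ and let $N$ vary, keeping track of how the estimates depend on $\W$ through a single number $\Delta\ge1$. The following are our versions of the two requirements in \cite{BJ}.

\begin{requirement}\label{req:expansion}
The model is defined for all admissible $N\ge\Delta$, and there are numbers $u_j(\gamma)$ such that
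\[
\Big|\E[\tr\pi_N(\gamma)]-\sum_{j=0}^{s-1}\frac{u_j(\gamma)}{N^j}\Big|\le\Big(\frac{\Delta s^2}{N}\Big)^s
\]
for all $\gamma\in\Gamma$, all $s\ge\max(1,|\gamma|)$, and all admissible $N\ge\Delta s^2$.
\end{requirement}

The second requirement concerns a self-adjoint $x\in\C[\Gamma]$, a level $\rho\ge0$ and an integer $\mu\ge2$. It forces $u_0,\dots,u_{\mu-1}$ to ignore the spectrum outside $[-\rho,\rho]$.

\begin{requirement}\label{req:tempered}
We have $\P(\|\pi_N(x)\|>\rho)=O(N^{-\mu})$ as $N\to\infty$. The implied constant may depend arbitrarily on $\W$, $x$, $\rho$ and $\mu$.
\end{requirement}

\begin{theorem}\label{thm:criterion}
Suppose that Requirements \ref{req:expansion} and \ref{req:tempered} hold and that $\|x\|_1\le1$. Then for all $0<\eps\le1$ and all admissible $N\ge\Delta$,
\[
\P\big(\|\pi_N(x)\|\ge\rho+\eps\big)\le N\Big(\frac{C\mu^9|x|^4}{\eps^5}\cdot\frac{\Delta}{N}\Big)^{\mu}.
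\]
\end{theorem}

The constant that our proof gives in Requirement \ref{req:tempered} is exponential in $D$. Theorem \ref{thm:criterion} replaces it by one of order $\Delta^\mu$.

\subsubsection*{Verifying Requirement \ref{req:expansion}}
We show that one can take $\Delta=CD\ell^4$. There is no usable exact formula for the number of $\W$-free actions, so we work with switchings, which go back in this context to \cite{ES,MWW}. A switching cuts a cycle of a given subgraph open. We expand the event that it creates a forbidden cycle by inclusion--exclusion, graded by Euler characteristic. The result is a linear recursion for subgraph densities that can be iterated to any order.

\subsubsection*{Verifying Requirement \ref{req:tempered}}
Outside an event of probability $O(N^{-\mu})$, all balls of slowly growing radius contain few cycles. This is the tangle-free condition of \cite{Fri,Bor}. If these cycles are also long, an eigenvector with an outlying eigenvalue must be delocalized, in the spirit of \cite{Kah,BL}. Such an outlier survives many changes to the permutations, so Talagrand's inequality makes it extremely unlikely.

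Concentration of measure was used to control higher coefficients for classical ensembles in \cite{CGV}. Polynomial tail bounds for unconditioned permutations are studied in \cite{Fri,CGTV,Tail}.

\begin{remark*}
The covers in Theorem \ref{thm:surfaces} are not uniformly distributed. We prove nothing about uniform covers or Weil--Petersson surfaces conditioned on their systole, or about the output of the greedy process in \cite{LS}.
\end{remark*}

\subsection{Reader's guide}
Theorem \ref{thm:criterion} is proved in Section \ref{sec:criterion}. Section \ref{sec:patterns} introduces switchings and gives first estimates. The two requirements are verified in Sections \ref{sec:expansion} and \ref{sec:tempered}. Section \ref{sec:applications} deduces Theorems \ref{thm:graphs}--\ref{thm:surfaces}.

\section{The requirements imply norm bounds}\label{sec:criterion}

We follow the scheme of \cite{CGTV,MPvH,BJ}, with explicit dependence on $\Delta$, $\mu$ and $|x|$. Extend the $u_j$ linearly to $\C[\Gamma]$, and let $T_q$ be the Chebyshev polynomial of degree $q$.

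\begin{proposition}[master inequality]\label{prop:master}
Assume Requirement \ref{req:expansion}, and let $x$ be self-adjoint with $\|x\|_1\le1$. For $q\ge1$, put $\Theta_q=C\Delta(\mu q|x|)^4$. Then $|u_j(T_q(x))|\le3\Theta_q^j$ for $j<\mu$, and for all admissible $N\ge\Delta$,
\[
\Big|\E[\tr T_q(\pi_N(x))]-\sum_{j<\mu}\frac{u_j(T_q(x))}{N^j}\Big|\le4\Big(\frac{\Theta_q}{N}\Big)^\mu .
\]
\end{proposition}

\begin{proof}
Put $s=\mu+q|x|$ and $P(z)=\sum_{j<s}u_j(T_q(x))z^j$. Let $N_0$ be the least admissible integer that is at least $3m_0\Delta s^2$. The Chebyshev recurrence gives $\|T_q(x)\|_1\le3^q$. Hence for admissible $N\ge N_0$,
\begin{equation}\label{eq:approx}
\big|\E[\tr T_q(\pi_N(x))]-P(1/N)\big|\le3^q\Big(\frac{\Delta s^2}{N}\Big)^s\le\Big(\frac{\Delta s^2}{N}\Big)^\mu .
\end{equation}
The expectation has absolute value at most $1$, so $|P(1/N)|\le2$.

Let $I=[0,1/N_0]$ and $\Theta=2s^2N_0\le\Theta_q$. Markov's inequality states that $\|Q'\|_I\le\Theta\|Q\|_I$ for every polynomial $Q$ of degree at most $s$. Each point of $I$ lies within $m_0/(2N_0^2)$ of one of the points $1/N$ above. Therefore
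\[
\|P\|_I\le2+\frac{m_0s^2}{N_0}\|P\|_I\le2+\tfrac13\|P\|_I .
\]
It follows that $\|P^{(j)}\|_I\le3\Theta^j$ for all $j\ge0$, which bounds the coefficients.

For $N\ge N_0$, the second claim follows from \eqref{eq:approx} and Taylor's theorem. For $N<N_0$ we have $\Theta/N\ge2$, and its left side is at most $1+3\sum_{j<\mu}(\Theta/N)^j\le4(\Theta/N)^\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Put $\omega=4\mu+2\le5\mu$. Convolve the indicator of $\{\theta:|\cos\theta|\ge\rho+\eps/2\}$ with $\omega$ copies of the uniform probability density on $[-\eps/(2\omega),\eps/(2\omega)]$. The result is even and $2\pi$-periodic, so it equals $h(\cos\theta)$ for a continuous $h\colon[-1,1]\to[0,1]$. We have $h(t)=0$ for $|t|\le\rho$ and $h(t)=1$ for $|t|\ge\rho+\eps$.

Taking Fourier coefficients gives $h=\sum_{q\ge0}a_qT_q$ with $|a_q|\le2(2\omega/(\eps q))^\omega$ for $q\ge1$. Thus
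\[
\sum_{q\ge1}q^{4\mu}|a_q|\le(C\mu/\eps)^{5\mu}.
\]
By Proposition \ref{prop:master}, the series $\nu_j=\sum_qa_qu_j(T_q(x))$ converges for $j<\mu$, and
\begin{equation}\label{eq:smooth}
\Big|\E[\tr h(\pi_N(x))]-\sum_{j<\mu}\frac{\nu_j}{N^j}\Big|\le\Big(\frac{C\mu^9|x|^4\Delta}{\eps^5N}\Big)^\mu .
\end{equation}
The term $q=0$ contributes no error, because $\tr\pi_N(1)=1-1/N$ and $\mu\ge2$.

Requirement \ref{req:tempered} gives $\E[\tr h(\pi_N(x))]=O(N^{-\mu})$. Letting $N\to\infty$ in \eqref{eq:smooth}, we find that $\nu_0=\dots=\nu_{\mu-1}=0$. Now return to an arbitrary admissible $N\ge\Delta$. If $\|\pi_N(x)\|\ge\rho+\eps$, then $N\tr h(\pi_N(x))\ge1$. The theorem therefore follows from \eqref{eq:smooth}.
\end{proof}

\section{Patterns and switchings}\label{sec:patterns}

\subsection{Patterns}
We use a combinatorial version of the subcovers of Puder and Zimhoni \cite{PZ}. Let $M$ be the maximum of $2$ and the orders of the finite factors.

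Give each point one \emph{port} for every finite factor, and an outgoing and an incoming port for every infinite factor. A \emph{block} for a finite factor $G_i$ is a set of points with a free transitive $G_i$-action. It occupies the $G_i$-port of each of its points. A block for an infinite factor is an arrow $u\to v$, possibly a loop. It occupies the corresponding outgoing port of $u$ and incoming port of $v$. A \emph{pattern} is a set of points together with a set of blocks in which no port is occupied twice. Actions are precisely the patterns with no vacant port.

We view a pattern $Y$ as a bipartite graph. Its vertices are the points and the blocks, and it has one edge for each occupied port. Let $\chi(Y)$ and $b_1(Y)$ be its Euler characteristic and first Betti number. The \emph{size} $|Y|$ is the number of edges plus the number of isolated points. It is at least the number of points.

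A letter leaves a point through a port, crosses a block, and arrives through a port. A word is reduced exactly when each arrival port differs from the next departure port, so reduced words trace non-backtracking paths. A \emph{forbidden cycle} is a closed path traced by a rotation of a word in $\W$. It does not backtrack even at its base point, and so it never enters a hanging tree. A pattern is \emph{$\W$-free} if it has no forbidden cycle.

For a finite pattern $Y$, let $\emb(Y,\phi)$ be the number of embeddings of $Y$ in the action $\phi$, that is, of injections on points that respect every step defined in $Y$. Our main object is the density
\[
f_N(Y)=N^{-\chi(Y)}\,\E[\emb(Y,\phi)].
\]
We have $f_N(\emptyset)=1$, and $f_N(Y)=0$ unless $Y$ is $\W$-free. We need three operations.

\smallskip
\emph{Filling.} To fill a vacant port, add a block that occupies it. Each of the other ends of the block is either a new point or a point already present. We call the latter a \emph{collision}. Each collision lowers $\chi$ by one, and a block without collisions is \emph{pendant}. Given a vacant port of $Y$, every embedding of $Y$ in an action extends to exactly one of the fillings, and it does so uniquely.

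\smallskip
\emph{Cutting.} Let $e$ be an edge on a cycle of $Y$, attached to the point $v$. We form $Y_e$ by detaching $e$ from $v$ and attaching it to a new point. Then
\[
|Y_e|=|Y|,\qquad\chi(Y_e)=\chi(Y)+1,\qquad b_1(Y_e)=b_1(Y)-1.
\]
If $Y$ is $\W$-free, then so is $Y_e$, since it maps onto $Y$.

\smallskip
\emph{Switching.} Suppose that a port $\port$ is occupied at two points $v\ne v'$. The switching at $(\port,v,v')$ exchanges the endpoints $v$ and $v'$ of these two edges. On an action, it conjugates a finite factor by the transposition $(v\,v')$, or composes a generator of an infinite factor with it. A path in the switched action consists of steps of the original action and of \emph{jumps} between $v$ and $v'$, with one jump for each use of a switched edge.

\subsection{Switchings between distant points}
A \emph{cyclic subword} of $w$ is a nonempty subword of a rotation of $w$. In a given action, call distinct points $v,v'$ \emph{distant} if no cyclic subword of a word in $\W$ maps one of them to the other. All but at most $3D\ell^2$ points are distant from a given point.

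\begin{lemma}\label{lem:distant}
Let $w\in\W$, and let $\phi$ be an action in which no nonempty proper subword of $w$ has a fixed point. Let $\phi'$ be obtained by a switching between distant points. Then every fixed point of $w$ in $\phi'$ is a fixed point of $w$ in $\phi$. In particular, such switchings preserve $\W$-freeness.
\end{lemma}

\begin{proof}
It suffices to show that a closed path of $w$ in $\phi'$ has no jump. Suppose that it has one. As $w$ is cyclically reduced, there is at most one jump between any two cyclically consecutive letters. The jumps therefore divide the closed path into $\phi$-paths labelled by cyclic subwords of $w$, with endpoints in $\{v,v'\}$.

Since $v$ and $v'$ are distant, each of these segments is closed. A single jump would leave a segment from one of the two points to the other, so there are at least two segments. At most one of them runs across the base point. Another one is then labelled by a nonempty proper subword of $w$, contrary to the hypothesis. The last assertion follows because $\W$ is hereditary.
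\end{proof}

\begin{lemma}\label{lem:positive}
If $N\ge6D\ell^2$ is admissible, then $\P_0(\phi\text{ is $\W$-free})\ge9^{-D}$.
\end{lemma}

\begin{proof}
Order $\W$ by increasing length and fix $w\in\W$. Let $\Omega$ be the set of actions in which no earlier word has a fixed point. By heredity, no nonempty proper subword of $w$ or of an earlier word has a fixed point in such an action. Let $n_j$ count the actions in $\Omega$ in which $w$ has exactly $j$ fixed points. It suffices to prove $|\Omega|\le9n_0$.

Take $\phi\in\Omega$, a fixed point $v$ of $w$, and one of the at least $N/2$ points $v'$ distant from $v$. Switch at $(\port,v,v')$, where $\port$ is the arrival port of the last letter of $w$, and call the result $\phi'$. The $\phi$-path of $w$ from $v$ leaves through a port other than $\port$, and its intermediate points differ from $v$ and $v'$. Hence $vw=v'$ in $\phi'$. It follows that $(\phi,v,v')\mapsto(\phi',v)$ is injective. By Lemma \ref{lem:distant}, the action $\phi'$ lies in $\Omega$ and has fewer fixed points of $w$ than $\phi$. Thus
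\[
\sum_{j\le J}jn_j\le2\sum_{j<J}n_j\qquad(J\ge1).
\]
The cases $J=1,2$ give $n_1,n_2\le2n_0$. Taking $J>N$ gives $\sum_{j\ge3}n_j\le2n_0+n_1\le4n_0$.
\end{proof}

\begin{lemma}\label{lem:apriori}
If $Y$ is nonempty and $N\ge2|Y|(|Y|+3D\ell^2)$ is admissible, then $f_N(Y)\le2$.
\end{lemma}

\begin{proof}
Let $e$ be an edge on a cycle of $Y$, occupying the port $\port$ of $v$. Take a $\W$-free action, an embedding $\iota$ of $Y$, and a point $v'\notin\iota(Y)$ distant from $\iota(v)$. Switching at $(\port,\iota(v),v')$ produces a $\W$-free action with an embedding of $Y_e$, from which the original data can be recovered. Hence
\[
\Big(1-\frac{|Y|+3D\ell^2}{N}\Big)f_N(Y)\le f_N(Y_e).
\]
At most $|Y|$ cuts lead to a forest. A forest has density at most $1$, since an embedding is determined by one point in each component. Bernoulli's inequality finishes the proof.
\end{proof}

\section{Asymptotic expansion of conditioned traces}\label{sec:expansion}

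Throughout this section, $S\ge1$ is an integer and $N\ge CD\ell^4S^2$ is admissible, with $C$ sufficiently large. All patterns that occur will have size at most $6M^2\ell S$, so their densities are at most $2$ by Lemma \ref{lem:apriori}.

We say that a function $F$ of $N$ is a \emph{correction with parameters $(\Lambda,B)$} if, for each $1\le s\le S$,
\begin{equation}\label{eq:correction}
\Big|F(N)-\sum_{j=1}^{s-1}N^{-j}\sum_Hc_j(H)f_N(H)\Big|\le\Big(\frac{\Lambda}{N}\Big)^s ,
\end{equation}
where the coefficients do not depend on $N$, satisfy $\sum_H|c_j(H)|\le\Lambda^j$, and vanish unless $|H|\le B+M\ell j$. A sum of $k$ such corrections is a correction with parameters $(k\Lambda,B)$.

\subsection{The effect of one switching}

\begin{proposition}\label{prop:switch}
Let $Z$ be a pattern with $|Z|\le4M\ell S$, and let $Z'$ be its switching at $(\port,v,v')$. If both are $\W$-free, then $f_N(Z)-f_N(Z')$ is a correction with parameters $(CD\ell^3S,|Z|)$.
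\end{proposition}

\begin{proof}
An embedding of $Z$ in $\phi$ determines a switching $\phi'$ of $\phi$, and the same map embeds $Z'$ in $\phi'$. Let $\bad(Z,\phi)$ count the embeddings for which $\phi'$ is not $\W$-free, and define $\bad(Z',\phi)$ symmetrically. Counting the cases in which both actions are $\W$-free gives
\[
\E[\emb(Z,\phi)-\bad(Z,\phi)]=\E[\emb(Z',\phi)-\bad(Z',\phi)].
\]
Since $\chi(Z)=\chi(Z')$, it is enough by symmetry to show that $N^{-\chi(Z)}\E[\bad(Z,\phi)]$ is a correction with the stated parameters.

An \emph{extension} $H$ of $Z$ is obtained by adding blocks together with their points. Its \emph{excess} is $j(H)=\chi(Z)-\chi(H)$, and $H'$ denotes its switching at $(\port,v,v')$. Call $H$ \emph{covered} if it is $\W$-free and every added block lies on a forbidden cycle of $H'$. In particular, $Z$ itself is covered.

\smallskip
\noindent\emph{Step 1: counting extensions.}
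An \emph{exploration} starts from $Z$ and proceeds in rounds. In each round we choose a rotation of a word in $\W$ and trace it from $v$ or $v'$ in the switched pattern, filling vacant ports as the path requires. Every round must contain a collision. The last round may be interrupted immediately after a filling with a collision.

An exploration with $j\ge1$ collisions produces an extension of excess $j$ and size at most $|Z|+M\ell j$. It has at most $j$ rounds, each with at most $2D\ell$ choices of word and starting point. It places at most $M\ell j$ ends of blocks, and we must specify which of them are collisions and where these land. For $j\le S+M$, the number of explorations is therefore at most
\begin{equation}\label{eq:count}
2j(2D\ell)^j\binom{M\ell j}{j}(|Z|+M\ell j)^j\le(CD\ell^3S)^j .
\end{equation}

Let $H_1\subsetneq H_2$ be covered. Choose a forbidden cycle of $H_2'$ through a block outside $H_1$. Since $H_2$ is $\W$-free, this cycle passes through $v$ or $v'$. Tracing it from there, starting with $H_1'$, must produce a collision, as otherwise the cycle would enter a hanging tree. By repeating this, we can continue any uninterrupted exploration of $H_1$ to one of $H_2$. In particular $j(H_1)<j(H_2)$, and every covered extension comes from an exploration. So \eqref{eq:count} also bounds the number of covered extensions of excess $j$, up to isomorphism fixing $Z$.

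\smallskip
\noindent\emph{Step 2: inclusion--exclusion.}
Let $\beta(H)$ be $1$ if $H'$ has a forbidden cycle, and $0$ otherwise. Define
\[
c(H)=\sum_{Z\subseteq J\subseteq H}(-1)^{\#\{\text{blocks of $H$ not in $J$}\}}\beta(J),
\]
where $J$ runs over extensions of $Z$. Then $c(Z)=0$. If an added block lies on no forbidden cycle of $H'$, the terms cancel in pairs. So for $\W$-free $H$, we have $c(H)=0$ unless $H$ is covered. We claim that covered extensions satisfy
\begin{equation}\label{eq:mobius}
|c(H)|\le32^{j(H)}.
\end{equation}

Let $j=j(H)\ge1$. In the graph $H'$, collapse $Z'$ to a single root vertex and repeatedly delete leaves other than the root. What remains is connected, has first Betti number $j$, and contains all added blocks. The root and the vertices of degree at least three number at most $2j$. They are joined by at most $3j$ paths whose inner vertices have degree two.

Partition the added blocks into at most $5j$ classes: a singleton for each block of degree at least three, and one class for the inner blocks of each path that has any. A forbidden cycle that visits one block of a class visits all of them. Thus $\beta(J)$ depends only on which classes are contained entirely in $J$. The signs of the proper subsets of a class sum to $-1$. Hence $c(H)$ is a sum of at most $2^{5j}$ terms in $\{0,\pm1\}$, which proves \eqref{eq:mobius}.

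\smallskip
\noindent\emph{Step 3: truncation.}
Fix a $\W$-free action $\phi$ and an embedded copy of $Z$. M\"obius inversion gives
\[
\beta(\phi)=\sum_{H\subseteq\phi\text{ covered}}c(H).
\]
Let $H^*$ be the largest covered extension inside $\phi$, obtained by adding all blocks on forbidden cycles of $\phi'$. If $j(H^*)<s$, then restricting the sum to $j(H)<s$ changes nothing.

If $j(H^*)\ge s$, then by \eqref{eq:mobius} the restricted sum differs from $\beta(\phi)$ by at most $32^s$ times the number of covered $H\subseteq\phi$ with $j(H)<s$, including $Z$. By Step 1, an exploration of such an $H$ can be continued inside $H^*$. Interrupt it as soon as it has at least $s$ collisions. It then has fewer than $s+M$ collisions. Moreover, it arises from at most $s$ choices of $H$, since $H$ is the state after fewer than $s$ complete rounds.

Now sum over the embeddings of $Z$ and take expectations. An embedding of $Z$ extends in at most one way to the outcome $H$ of an exploration, and
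\[
N^{-\chi(Z)}\E[\emb(H,\phi)]=N^{-j(H)}f_N(H).
\]
Using \eqref{eq:count} and $f_N\le2$, we obtain
\[
\Big|\frac{\E[\bad(Z,\phi)]}{N^{\chi(Z)}}-\sum_{\substack{H\text{ covered}\\1\le j(H)<s}}\frac{c(H)f_N(H)}{N^{j(H)}}\Big|
\le2s\,32^s\sum_{j=s}^{s+M-1}\Big(\frac{CD\ell^3S}{N}\Big)^j ,
\]
where $H$ runs over isomorphism types fixing $Z$. Together with \eqref{eq:count} and \eqref{eq:mobius}, this gives \eqref{eq:correction} after enlarging $C$.
\end{proof}

\subsection{Expansion of densities}

\begin{lemma}\label{lem:recursion}
If $Y$ is $\W$-free and $|Y|\le3M\ell S$, then $f_N(Y)-1$ is a correction with parameters $(\Lambda_0,|Y|+M)$, where $\Lambda_0=CD\ell^4S^2$.
\end{lemma}

\begin{proof}
Besides switchings, we use two simpler moves and their inverses. Adding an isolated point to a pattern $Z$ with $k$ points multiplies its density by $1-k/N$. If $Z^\circ$ is obtained from $Z$ by attaching a pendant block at a vacant port, then
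\[
f_N(Z)=f_N(Z^\circ)+\sum_{j=1}^{M-1}N^{-j}\sum_Hf_N(H),
\]
where $H$ runs over the at most $(M|Z|)^j$ fillings of this port with $j$ collisions. For $|Z|\le4M\ell S$, both moves therefore change the density by a correction with the parameters of Proposition \ref{prop:switch}.

Let $e$ be an edge on a cycle of $Y$, occupying the port $\port$ of $v$. We pass from $Y$ to $Y_e$ in four moves. Add an isolated point $v'$. Attach a pendant block at its port $\port$. Switch at $(\port,v,v')$. Finally, remove the pendant block that now hangs at $v$. All the patterns involved are $\W$-free and have size at most $|Y|+M$.

After at most $|Y|$ cuts we reach a forest. Removing pendant blocks and isolated points reduces it to the empty pattern in at most $|Y|$ further moves. Thus $f_N(Y)-1$ is a sum of at most $5|Y|\le15M\ell S$ corrections with parameters $(CD\ell^3S,|Y|+M)$.
\end{proof}

\begin{proposition}\label{prop:densities}
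Put $\Lambda=2\Lambda_0$. If $0\le s\le S$ and $|Y|\le MS+2M\ell(S-s)$, then there is a polynomial $P_{Y,s}$ of degree less than $s$ such that
\[
|f_N(Y)-P_{Y,s}(1/N)|\le2(\Lambda/N)^s .
\]
\end{proposition}

\begin{proof}
We use induction on $s$. If $s=0$, or if $Y$ is not $\W$-free, take $P_{Y,s}=0$. Otherwise apply Lemma \ref{lem:recursion} at order $s$. A pattern $H$ that occurs with $N^{-j}$ has size at most $|Y|+2M\ell j$, so the induction hypothesis applies to it at order $s-j$. Set
\[
P_{Y,s}(z)=1+\sum_{j=1}^{s-1}z^j\sum_Hc_j(H)P_{H,s-j}(z).
\]
The error is at most $N^{-s}\big(\Lambda_0^s+2\sum_{j=1}^{s-1}\Lambda_0^j\Lambda^{s-j}\big)\le2(\Lambda/N)^s$.
\end{proof}

\subsection{Expansion of traces}

\begin{theorem}\label{thm:expansion}
Requirement \ref{req:expansion} holds with $\Delta=CD\ell^4$.
\end{theorem}

\begin{proof}
The model is defined for $N\ge\Delta$ by Lemma \ref{lem:positive}. We have $\Tr\pi_N(\gamma)=\fix(\gamma)-1$, where $\fix$ counts fixed points. The case $\gamma=1$ is immediate, so let $1\le|\gamma|\le S$.

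Trace $\gamma$ from a single point, filling ports as needed, and keep the outcomes $Y$ in which the path closes up. Then $\fix(\gamma)=\sum_Y\emb(Y,\phi)$. Each outcome has size at most $MS$ and has $j=1-\chi(Y)\ge1$ collisions. There are at most $(MS)^{2j}\le(\Lambda/2)^j$ outcomes with $j$ collisions, and
\[
N^{-1}\E[\fix(\gamma)]=\sum_{j\ge1}N^{-j}\sum_{\chi(Y)=1-j}f_N(Y).
\]
Apply Proposition \ref{prop:densities} to each term with $s=\max(S-j,0)$. For $N\ge\Lambda$, this approximates the sum by a polynomial in $1/N$ of degree less than $S$, with error at most $\sum_{j\ge1}2^{1-j}(\Lambda/N)^S=2(\Lambda/N)^S$.

After subtracting $1/N$, we get such an approximation of $\E[\tr\pi_N(\gamma)]$ with error at most $(3\Lambda/N)^S$. Its coefficients are determined by the limit $N\to\infty$, so they do not depend on $S$. Since $3\Lambda\le\Delta S^2$ for a suitable $C$, the theorem follows.
\end{proof}

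\section{Temperedness to high order}\label{sec:tempered}

In this section we fix $\W$, a self-adjoint $x$ with $\|x\|_1\le1$, a number $0<\eps\le1$, and integers $\mu\ge2$ and $p\ge1$. Put $\rho_0=\|\lambda(x)\|\le1$. We make three assumptions.
\begin{enumerate}[(a)]
\item In the unconditioned model, $\liminf_N\P_0(\|\pi_N(x)\|\le\rho_0+\eps)>0$.
\item Every element of infinite order in the support of $x^{2p}$ is conjugate to a word in $\W$.
\item We have $2(\mu+1)|x|<\eps(1+\eps)^{2p}$.
\end{enumerate}

\subsection{Actions with few cycles}

\begin{lemma}\label{lem:fewcycles}
If $\phi$ is a transitive $\W$-free action, possibly infinite, with $b_1(\phi)\le\mu+1$, then $\|\phi(x)\|\le\rho_0+\eps$.
\end{lemma}

\begin{proof}
Suppose not. After changing the sign of $x$ if necessary, the spectral projection $\Pi$ of $\phi(x)$ for $(\rho_0+\eps,\infty)$ is nonzero. Let $\xi$ be a unit vector in its range. By (b), every diagonal entry of $\phi(x)^{2p}$ equals the coefficient of the identity in $x^{2p}$, which is at most $\rho_0^{2p}$. Hence
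\[
|\xi(v)|^2\le\langle\Pi\delta_v,\delta_v\rangle\le\Big(\frac{\rho_0}{\rho_0+\eps}\Big)^{2p}\le(1+\eps)^{-2p}
\]
for every point $v$.

The graph of the regular action is a tree, and it covers the graph of $\phi$. Delete at most $\mu+1$ edges of $\phi$ to obtain a spanning tree, and lift this tree. Transporting $\xi$ to the lift gives a unit vector $\tilde\xi\in\ell^2(\Gamma)$.

The inner product $\langle\lambda(\gamma)\tilde\xi,\tilde\xi\rangle$ is obtained from $\sum_v\xi(v\gamma)\overline{\xi(v)}$ by omitting some terms. A term can be omitted only if the path of $\gamma$ from $v$ uses a deleted edge. This path has $2|\gamma|$ edges, and a given edge occurs in a given position for at most one $v$. So at most $2(\mu+1)|\gamma|$ terms are omitted. Therefore
\[
\rho_0+\eps\le\langle\phi(x)\xi,\xi\rangle\le\rho_0+2(\mu+1)|x|(1+\eps)^{-2p},
\]
which contradicts (c).
\end{proof}

\subsection{Delocalized outliers}
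Regard $\sigma\in\Sym(N)^m$ as a vector with coordinates $\sigma_i(u)$. Let $J(\sigma,\sigma')$ be the set of coordinates at which $\sigma$ and $\sigma'$ differ. For a nonempty $A\subseteq\Sym(N)^m$, the \emph{convex distance} is
\[
d_T(\sigma,A)=\sup_{\alpha\ge0,\ \|\alpha\|_2=1}\ \min_{\sigma'\in A}\ \sum_{k\in J(\sigma,\sigma')}\alpha_k .
\]
Talagrand's inequality \cite[Section 5]{Tal}, extended to independent permutations by McDiarmid \cite{McD}, states that under the uniform measure
\begin{equation}\label{eq:talagrand}
\Pr(A)\,\Pr\big(d_T(\sigma,A)\ge t\big)\le e^{-t^2/16}\qquad(t\ge0).
\end{equation}

\begin{lemma}\label{lem:delocalized}
Let $\mathcal E_\delta$ be the event that some unit vector $\xi\perp\1$ satisfies $\|\xi\|_\infty\le\delta$ and $|\langle\phi(x)\xi,\xi\rangle|\ge\rho_0+2\eps$. Then
\[
\P_0\big(\|\pi_N(x)\|\le\rho_0+\eps\big)\,\P_0(\mathcal E_\delta)\le\exp\Big(-\frac{\eps^4}{2^{10}|x|^2\delta^2}\Big).
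\]
\end{lemma}

\begin{proof}
Realize $\P_0$ by a uniform $\sigma\in\Sym(N)^m$. The generator of an infinite factor $G_i$ acts as $\sigma_i$, and a finite factor $G_i$ acts by the conjugate under $\sigma_i$ of a fixed free action. A step $u\mapsto u'$ made by a letter of $G_i$ remains valid as long as $\sigma_i(u)$ and $\sigma_i(u')$ are unchanged. The path of $\gamma$ from $v$ is thus certified by a set $I(v,\gamma)$ of at most $2|\gamma|$ coordinates. Each coordinate lies in $I(v,\gamma)$ for at most $2|\gamma|$ points $v$.

Let $\sigma\in\mathcal E_\delta$, with action $\phi$ and vector $\xi$. Define
\[
\alpha_k=\sum_\gamma|x_\gamma|\sum_{v:\,k\in I(v,\gamma)}|\xi(v)|^2 .
\]
Then $\|\alpha\|_1\le2|x|$ and $\|\alpha\|_\infty\le2|x|\delta^2$, so $\|\alpha\|_2\le2|x|\delta$.

Let $A$ be the event $\|\pi_N(x)\|\le\rho_0+\eps$, which we may assume nonempty. Take $\sigma'\in A$, with action $\phi'$, and let $B_\gamma$ be the set of $v$ for which $I(v,\gamma)$ meets $J(\sigma,\sigma')$. The vector $(\phi(\gamma)-\phi'(\gamma))\xi$ is supported on $B_\gamma$ and has norm at most $2$. By Cauchy--Schwarz and $\|x\|_1\le1$,
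\[
\eps\le|\langle(\phi(x)-\phi'(x))\xi,\xi\rangle|\le2\sum_\gamma|x_\gamma|\,\|\xi\1_{B_\gamma}\|_2\le2\Big(\sum_{k\in J(\sigma,\sigma')}\alpha_k\Big)^{1/2}.
\]
Hence $d_T(\sigma,A)\ge\eps^2/(8|x|\delta)$, and \eqref{eq:talagrand} applies.
\end{proof}

\subsection{The tail bound for a fixed set of words}

\begin{theorem}\label{thm:tempered}
Under assumptions \textup{(a)--(c)}, Requirement \ref{req:tempered} holds with $\rho=\rho_0+2\eps$.
\end{theorem}

\begin{proof}
Let $L=\lfloor\sqrt{\log N}\rfloor$. For a point $v$, let $Y_v$ be the pattern formed by all blocks crossed by words of length at most $2L|x|$ starting at $v$. Reveal $Y_v$ under $\P_0$ by successive fillings. This involves at most $Q=N^{o(1)}$ points and ends of blocks. Each end is uniform among the points at which the relevant port is still vacant, so it is a collision with conditional probability at most $2Q/N$. The number of collisions is $b_1(Y_v)$. Therefore
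\begin{equation}\label{eq:tangle}
\P_0\big(b_1(Y_v)\ge\mu+2\text{ for some }v\big)\le N(2Q^2/N)^{\mu+2}=O(N^{-\mu}).
\end{equation}

Suppose that $\phi$ is $\W$-free and lies outside this event. Complete $Y_v$ to an action $\phi_v$ by repeatedly attaching pendant blocks. Lemma \ref{lem:fewcycles} applies to $\phi_v$, and words of length at most $2L|x|$ trace the same paths from $v$ in both actions. Hence
\[
\langle\phi(x)^{2L}\delta_v,\delta_v\rangle=\langle\phi_v(x)^{2L}\delta_v,\delta_v\rangle\le(\rho_0+\eps)^{2L}.
\]
If $\|\pi_N(x)\|>\rho$, there is a unit eigenvector $\xi\perp\1$ whose eigenvalue has absolute value greater than $\rho$. The last inequality gives
\[
\|\xi\|_\infty\le\delta_N:=\Big(\frac{\rho_0+\eps}{\rho_0+2\eps}\Big)^{L}.
\]
Thus $\mathcal E_{\delta_N}$ occurs. Since $\delta_N^{-2}/\log N\to\infty$, Lemma \ref{lem:delocalized} and (a) show that $\P_0(\mathcal E_{\delta_N})$ decays faster than every power of $N$.

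Together with \eqref{eq:tangle}, this yields $\P_0(\phi\text{ is $\W$-free and }\|\pi_N(x)\|>\rho)=O(N^{-\mu})$. By Lemma \ref{lem:positive}, conditioning on $\W$-freeness costs a factor of at most $9^D$.
\end{proof}

\section{Applications to graphs and surfaces}\label{sec:applications}

Combining Theorems \ref{thm:criterion}, \ref{thm:expansion} and \ref{thm:tempered}, we see that (a)--(c) imply
\begin{equation}\label{eq:main}
\P\big(\|\pi_N(x)\|\ge\|\lambda(x)\|+3\eps\big)\le N\Big(\frac{C\mu^9|x|^4\ell^4}{\eps^5}\cdot\frac DN\Big)^\mu
\end{equation}
for every admissible $N\ge CD\ell^4$. The constant depends only on $\Gamma$. We may therefore now let $\W$, $x$ and $\mu$ depend on $N$. When $\Gamma$ is a nonabelian free group, (a) holds for all $x$ and $\eps$, because uniformly random permutations converge strongly \cite{BC}.

\subsection{Free groups and regular graphs}

\begin{proof}[Proof of Theorem \ref{thm:free}]
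Let $\W$ consist of all cyclically reduced words of length at most $\ell=R$. This set is hereditary, and
\begin{equation}\label{eq:range}
D=O\big(N/(\log N)^{14}\big),\qquad\ell=O(\log N).
\end{equation}
By passing to subsequences, we may assume that $R$ is constant or tends to infinity. In the first case the theorem follows from \cite{BC} and Lemma \ref{lem:positive}.

Suppose that $R\to\infty$. Fix $\eps$ and a self-adjoint $x$ with $\|x\|_1\le1$. Then (b) holds with $p=\lfloor\ell/(2|x|)\rfloor$, which tends to infinity.
\begin{itemize}
\item If $D\le\sqrt N$, take $\mu=3$. Then (c) holds for large $N$, and the bound in \eqref{eq:main} is at most $N^{-1/2+o(1)}$.
\item If $D>\sqrt N$, take $\mu=\lceil\log N\rceil$. Now $p$ is at least a constant multiple of $\log N$, so (c) again holds for large $N$. By \eqref{eq:range}, the bound is $N\cdot O(1/\log N)^{\mu}=o(1)$.
\end{itemize}
This proves the upper bound on $\|\pi_N(x)\|$. For general $x$, apply it to a multiple of $x^*x$.

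For the lower bound, note that each fixed $\gamma\ne1$ eventually has no fixed point. Thus $\tr\pi_N((x^*x)^k)\to\langle\lambda(x^*x)^k\delta_1,\delta_1\rangle$ for every $k$. Taking $2k$-th roots and letting $k\to\infty$ gives $\liminf\|\pi_N(x)\|\ge\|\lambda(x)\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Take $\Gamma=\langle a\rangle*\langle b\rangle=C_2*C_d$ and $N=dn$. Regard the points as half-edges, the $b$-orbits as vertices, and the $a$-orbits as edges. Under $\P_0$ this is the configuration model.

Let $\W$ consist of all cyclically reduced words of length at most $\ell=2R$. These are the rotations of the words $ab^{i_1}\cdots ab^{i_j}$ with $1\le j\le R$ and $1\le i_1,\dots,i_j\le d-1$. Their closed paths correspond to the cyclically non-backtracking closed walks of length at most $R$. Hence an action is $\W$-free exactly when its graph has girth greater than $R$. Every simple graph arises from equally many configurations, so $\P$ induces the distribution in the theorem. Since $D\le4(d-1)^R$, the estimates \eqref{eq:range} hold.

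Put $y=d^{-1}\sum_{i=0}^{d-1}b^i$ and $x=yay$. Then $x$ is self-adjoint and $\|x\|_1=1$. In any action, $y$ is the orthogonal projection onto the functions that are constant on each vertex, and $x$ acts on these as $\mathcal A/d$. The regular action gives the $d$-regular tree. Therefore
\[
d\,\|\pi_N(x)\|=\|\mathcal A|_{\1^\perp}\|,\qquad d\,\|\lambda(x)\|=2\sqrt{d-1}.
\]

The configuration model is simple with probability bounded away from zero, so (a) follows from Friedman's theorem \cite{Fri,Bor}. That theorem and Lemma \ref{lem:positive} also settle the case of constant $R$. For $R\to\infty$, the upper bound follows from \eqref{eq:main} with the same choices of $p$ and $\mu$ as in the previous proof. The lower bound is the Alon--Boppana bound.
\end{proof}

\subsection{Hyperbolic surfaces}
Write $X=\Sigma\backslash\mathbf H^2$, and fix a finite generating set of $\Sigma$. We use three known results.
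\begin{enumerate}[(i)]
\item There are a nonabelian free group $\F$ of finite rank and a constant $K$ with the following property. For every $r\ge2$, some homomorphism $\Sigma\to\F$ maps the ball of radius $r$ injectively into the ball of radius $r^K$. This is the quantitative residual freeness of limit groups in \cite{LM}.
\item For $z\in\C[\F]$, we have $\|\lambda_\F(z)\|\le(1+|z|)^{3/2}\|z\|_2$ \cite{Haa}.
\item Let $\theta_N\colon\Sigma\to\Sym(N)$ be homomorphisms such that $\|\std\circ\theta_N(y)\|\to\|\lambda_\Sigma(y)\|$ for all $y\in\C[\Sigma]$. Then all new eigenvalues of the associated covers of $X$ are at least $1/4-o(1)$ \cite[Appendix A]{LM}.
\end{enumerate}
The passage from $\F$ to $\Sigma$ through (i) and (ii) is due to Louder and Magee. The estimate \eqref{eq:main} lets us carry it out while forbidding almost $N$ closed geodesics from lifting.

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
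Put $L=\log N-C_X\log\log N$, where $C_X$ will be chosen below. Fix $o\in\mathbf H^2$, and let
\[
B=\{\gamma\in\Sigma: \operatorname{dist}(o,\gamma o)\le L+2\operatorname{diam}X\}.
\]
Every conjugacy class of translation length at most $L$ meets $B$. Moreover, $|B|=O(e^L)$, and the elements of $B$ have word length $O(L)$. By (i), there is a homomorphism $\psi=\psi_N\colon\Sigma\to\F$ that is injective on $B$ and maps $B$ to words of length at most $L^{K_1}$. Here $K_1$ depends only on $X$, and $N$ is large.

Let $\W$ be the set of all cyclically reduced subwords of the reduced words $\psi(\gamma)$, for $\gamma\in B\setminus\{1\}$. In a free group, the cyclic reduction of a reduced word is one of its subwords. Hence $\W$ is hereditary and contains a conjugate of each of these $\psi(\gamma)$. Also
\[
\ell\le L^{K_1},\qquad D=O(e^LL^{2K_1}).
\]
Choose $C_X=10K_1+10$. Then $N\ge CD\ell^4$ for large $N$. Let $\phi_N$ be a uniformly random $\W$-free action of $\F$ on $[N]$, and let $X_N$ be the cover associated with $\theta_N=\phi_N\circ\psi$.

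A closed geodesic of length at most $L$ in $X_N$ would give an element of $B\setminus\{1\}$ with a fixed point under $\theta_N$. There is no such element, so $\sys(X_N)>L$.

Now fix $0<\eps\le1$ and a self-adjoint $y\in\C[\Sigma]$ with $\|y\|_1\le1$, and put $x=\psi(y)$. Let $p=\lfloor c_yL\rfloor$, with $c_y>0$ so small that $y$ and $y^{2p}$ are supported in $B$ for large $N$. Then $|x|\le L^{K_1}$, and (b) holds. Since $\psi$ is injective on $B$, (ii) gives
\[
\|\lambda_\F(x)\|^{2p}\le(1+L^{K_1})^{3/2}\|y^{2p}\|_2\le(1+L^{K_1})^{3/2}\|\lambda_\Sigma(y)\|^{2p}.
\]
Thus $\|\lambda_\F(x)\|\le\|\lambda_\Sigma(y)\|+\eps$ for large $N$.

Take $\mu=\lceil\log N\rceil$. Condition (c) holds for large $N$, because its left side is polynomial in $L$ and its right side is exponential in $L$. By \eqref{eq:main},
\[
\P\big(\|\std\circ\theta_N(y)\|\ge\|\lambda_\Sigma(y)\|+4\eps\big)\le N\cdot O\big((\log N)^{9+10K_1-C_X}\big)^{\mu}\le N^{-2}
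\]
for large $N$.

Apply the Borel--Cantelli lemma to rational $\eps$ and to a countable $\ell^1$-dense set of elements $y$. Almost surely, $\limsup\|\std\circ\theta_N(y)\|\le\|\lambda_\Sigma(y)\|$ for all self-adjoint $y$, and hence for all $y$. Each fixed $\gamma\ne1$ eventually lies in $B$ and has no fixed point, so the matching lower bound follows as in the proof of Theorem \ref{thm:free}.

Fix an outcome with these properties. By (iii), all new eigenvalues of $X_N$ are at least $1/4-o(1)$. In particular, $0$ is not a new eigenvalue for large $N$, so $X_N$ is connected.
\end{proof}

\end{document}
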